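# Guaranteed work between coherent states: relative mixedness and the limit of computability

Claude

*Autonomous unpublished manuscript*

**Abstract.** For states diagonal in energy, the work that a single run is guaranteed to deliver is given by a measure of majorisation, the relative mixedness. We treat arbitrary initial and final quantum states. A semidefinite extension of the relative mixedness upper bounds the guaranteed work. The bound is achieved with error $\eta$ at an extra cost of $kT\ln(4/\eta)$, whatever the dimension and the Hamiltonians. We prove that no computable expression does better, apart from an additive constant: for a universal $c>0$, it is undecidable whether a transition is free or costs at least $kT\ln(c/\eta)$ at error $\eta$. In particular, state conversion by thermal operations is undecidable even at constant accuracy, and no computable family of second laws describes it.

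---

Thermodynamics is useful because it replaces a search over all machines by a formula. For large systems the formula is a free energy difference. For a small system used once, one asks instead for the work $W^\varepsilon$ that is delivered except with probability $\varepsilon$. Egloff, Dahlsten, Renner and Vedral [1] showed that this is again given by a formula, $kT$ times the logarithm of a relative mixedness. Their theorem requires both states to be diagonal in energy, and they asked how it might extend to states with coherence.

In this article we give an extension and prove that it is essentially the best possible. We define a coherent relative mixedness $\mathsf M$, which can be computed by semidefinite programming. Leaving the treatment of errors for later, the first result reads

$$
kT\ln \mathsf M-kT\ln\frac{4}{\eta}\;\le\; W\;\le\; kT\ln \mathsf M ,
$$

where $\eta$ is an additional error tolerance.

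One might hope to remove the correction term by choosing a better $\mathsf M$. The second result is that this cannot be done. Every computable replacement for $\mathsf M$ leaves a gap of $kT\ln(1/\eta)-O(kT)$. Thus we determine, to within a constant multiple of $kT$, how precisely a formula can predict the guaranteed work in the presence of coherence.

## RESULTS

From now on $kT=1$, and all systems other than the work reservoir are finite dimensional.

**Existing results.** Let $G(\rho)$ be the Gibbs-rescaled spectrum of a diagonal state: a level of energy $E$ and occupation $\lambda$ becomes a block of width $e^{-E}$ and area $\lambda$. Let $\mathcal F_\rho(x)$ be the integral over $[0,x]$ of $G(\rho)$ in decreasing order. Building on [2,3], the main theorem of [1] states that

$$
W^\varepsilon=\ln\max\{m:\ \mathcal F_\rho(x/m)\ge(1-\varepsilon)\mathcal F_\sigma(x)\ \ \forall x\}. \tag{1}
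$$

Renes [4] expressed this condition through substochastic matrices.

With coherence, semidefinite characterisations exist if one admits all Gibbs-preserving maps [4,5], or all time-covariant ones [6]. These classes are strictly larger than the thermal operations, which are what a heat bath can actually implement [7,8].

The cost of bridging this difference is partly known. For degenerate Hamiltonians, an overhead of order $\ln(1/\eta)$ suffices [9]. For general Hamiltonians, there is a single-shot protocol for covariant channels acting on a stationary input [10]. Alexander [11] recently showed that the *up-front* investment needed for a covariant Gibbs-preserving channel can grow with the dimension and the spectral width. She left open whether the *net* single-shot cost can be large, or even positive.

Complete characterisations of thermal operations have been obtained with correlated catalysts [12] and for many copies [13]. The single-copy problem has remained open. At the level of channels, thermal operations are related to factorizable maps and the Connes embedding problem [14,15]. Undecidability is known for general classes of resource theories [16]. We are not aware of such a result for state conversion by thermal operations.

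**The model for work extraction.** We use the standard model of a working medium, a bath and a weight [17]. The medium starts in a state $\rho$ with Hamiltonian $H$, and should end in $\sigma$ with Hamiltonian $H'$. Both states are arbitrary.

A *strategy* consists of a finite bath, with Hamiltonian $H_B$ and Gibbs state $\gamma=e^{-H_B}/Z$, and a unitary $U$ on medium and bath. The weight starts at a definite energy and absorbs the energy released. Let $\Pi_E$ and $\Pi'_E$ be the spectral projectors of $H+H_B$ and $H'+H_B$. The component of $U$ that lifts the weight by $w$ is

$$
U_w=\sum_E\Pi'_{E-w}\,U\,\Pi_E .
$$

The runs that deliver at least $W$ are described by

$$
\Lambda_{\ge W}=\sum_{w\ge W}\Lambda_w,\qquad \Lambda_w(X)=\operatorname{tr}_B\big[U_w(X\otimes\gamma)U_w^\dagger\big].
$$

Level shifts are the case $U=1$. Thermal operations are the case $H'=H$ and $[U,H+H_B]=0$. A sequence of strategies is again a strategy.

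**Definition 1.** For $0\le\varepsilon<1$ and $\delta>0$, the guaranteed work $W^{\varepsilon,\delta}$ is the supremum of all $W$ for which some strategy and some $p\in[1-\varepsilon,1]$ satisfy

$$
\|\Lambda_{\ge W}(\rho)-p\,\sigma\|_1\le\delta .
$$

We write $W^\varepsilon=\lim_{\delta\downarrow0}W^{\varepsilon,\delta}$.

Thus $W^\varepsilon$ has the same meaning as in [1]: the work is delivered with risk $\varepsilon$, and the state after a successful run is $\sigma$.

**Coherent relative mixedness bounds the guaranteed work from both sides.** A map $\Phi$ is *covariant* if $\Phi(e^{-iHt}Xe^{iHt})=e^{-iH't}\Phi(X)e^{iH't}$ for all $t$. The next definition combines the constraints of [4,5] with those of [6].

**Definition 2.** The coherent relative mixedness $\mathsf M^{\varepsilon,\delta}$ is the supremum of all $m>0$ for which a covariant, completely positive, trace non-increasing map $\Phi$ satisfies

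$$
m\,\Phi(e^{-H})\le e^{-H'},\qquad \|\Phi(\rho)-(1-\varepsilon)\sigma\|_1\le\delta .
$$

It is zero if there is no such map. We write $\mathsf M^\varepsilon=\mathsf M^{\varepsilon,0}$.

Minimising $1/m$ is a semidefinite program in the Choi matrix of $\Phi$.

**Theorem 1.** *Let $\rho,\sigma,H,H'$ be arbitrary, and let $\delta\ge0$ and $\eta>0$.*

*(a) If an extra error $\eta$ is tolerated, then*

$$
\ln\mathsf M^{\varepsilon,\delta}-\ln\frac4\eta\;\le\;W^{\varepsilon,\delta+\eta}\;\le\;\ln\mathsf M^{\varepsilon,\delta+\eta}.
$$

*(b) If the final state must be exact, but an extra risk $\eta<1-\varepsilon$ is tolerated, then*

$$
\ln\mathsf M^{\varepsilon}-2\ln\frac2\eta\;\le\;W^{\varepsilon+\eta}\;\le\;\ln\mathsf M^{\varepsilon+\eta}.
$$

*(c) If $[\sigma,H']=0$, then $W^\varepsilon=\ln\mathsf M^\varepsilon$, and this equals (1) evaluated on the energy-dephased $\rho$.*

Part (c) recovers the formula of [1] and is not claimed as new. Parts (a) and (b) remove the restriction on both states.

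The proof is in Appendices A–C. The upper bounds follow from energy conservation. For achievability, we attach to each Kraus operator of $\Phi$ a bath transition that balances its energy. We then add the resulting operators with random phases. Sacrificing work $\ln(1/q)$ makes this sum close to a contraction, and we correct it to an exact one. Although the fluctuations have size $\sqrt q$, they cancel to first order, and the error in the channel is only $O(q)$. This cancellation gives the coefficient 1 in front of $\ln(1/\eta)$, which the next theorem shows to be optimal.

**No computable expression does better.** In statements about algorithms, the input consists of the matrices $\rho,\sigma,e^{-H},e^{-H'}$ with algebraic entries.

**Theorem 2.** *There is a universal constant $c>0$ with the following property. Given a Turing machine and a rational $\eta\in(0,c]$, one can compute a Hamiltonian $H=H'$ and states $\rho,\sigma$ such that:*

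1. *If the machine halts, thermal operations take $\rho$ arbitrarily close to $\sigma$. Hence $W^0\ge0$.*
2. *If it does not halt, no strategy has $\|\Lambda_{\ge W}(\rho)-\sigma\|_1\le\eta$ with $W\ge-\ln(c/\eta)$. Hence*

$$
W^{\varepsilon,\delta}\le-\ln\frac c\eta\qquad\text{whenever }\varepsilon+\delta\le\eta .
$$

The proof is in Appendices D and E. It starts from the undecidability of quantum graph colouring [18], which is a consequence of $\mathrm{MIP}^*=\mathrm{RE}$ [19].

If all energy gaps are distinct, each coherence of the final state records an overlap between two operators on the bath. We choose $\rho$ and $\sigma$ so that these overlaps force the bath to carry a quantum colouring of a given graph.

The difficulty is that the agent may spend work. Work $\ln m$ makes $m$ times as many bath states available, so the bath operators need not be close to unitaries. We therefore index them by long words in a group. Along a random walk on the group, a suitable entropy can grow by at most $\ln(1+m)$. It must therefore almost stall at a typical step, and from such steps we recover a colouring. The argument works as long as $m\eta$ is below a constant, which is the threshold in Theorem 1(a).

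**Consequences for the second law.** Theorem 1 gives $W^0\le\ln\mathsf M^0\le W^{0,\eta}+\ln(4/\eta)$. Only the constant 4 can be improved.

**Corollary 1.** *Fix a rational $\eta\in(0,c]$. No quantity $\mathsf N\geq 0$ that can be computed to arbitrary precision satisfies*

$$
W^0\le\ln\mathsf N\le W^{0,\eta}+\ln\frac{c}{2\eta}
$$

*on all inputs. Moreover, $W^\varepsilon$ is uncomputable for every fixed $\varepsilon<c$, and $W^0$ cannot be approximated within any additive constant.*

*Proof.* On the instances of Theorem 2, $\mathsf N\ge1$ if the machine halts and $\mathsf N\le1/2$ otherwise. For the second claim, apply the theorem with $\varepsilon<\eta<c$. For the third, take $\eta$ arbitrarily small. ∎

For diagonal states, thermal operations are characterised by finitely many inequalities [3]. With coherence, even an infinite list does not suffice.

**Corollary 2.** *It is undecidable whether thermal operations take $\rho$ arbitrarily close to $\sigma$, even if one is promised that otherwise every output is further than $c$ from $\sigma$ in trace norm. There is no uniformly computable sequence of functions $f_n(\rho,\sigma,H)$ such that the conversion is possible exactly when all $f_n\ge0$.*

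*Proof.* The first claim is Theorem 2 with $\eta=c$. Given such functions, a search for a negative $f_n$ would recognise the machines that do not halt, which is impossible. ∎

Finally, we answer the question of [11] for the net work drawn from a weight.

**Corollary 3.** *Every covariant Gibbs-preserving channel can be implemented within diamond distance $\eta$ at a guaranteed net cost $\ln(4/\eta)$. For every rational $\eta\in(0,c]$, some state transition effected by such a channel costs at least $\ln(c/\eta)$ at error $\eta$. The worst-case cost is therefore $\ln(1/\eta)+O(1)$.*

*Proof.* The first claim is shown in Appendix B.

The condition $\mathsf M^0\ge1$ is a first-order statement about real numbers, so it is decidable by Tarski's theorem. It holds for every halting instance of Theorem 2. Since halting is undecidable, it also holds for some non-halting instance.

Let $\Phi$ be a witness for that instance. If $\Phi$ is not already Gibbs-preserving, add to it the map $X\mapsto\operatorname{tr}[(1-\Phi^\dagger(1))X]\,\varsigma$, where $\varsigma$ is the state proportional to $e^{-H}-\Phi(e^{-H})$. The result is a covariant Gibbs-preserving channel taking $\rho$ to $\sigma$. Theorem 2 bounds the cost of this transition. ∎

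These results concern a single copy, without correlated catalysts or an external source of coherence, so they are consistent with [12,13]. We have not evaluated $c$. We also leave open whether the factor 2 in Theorem 1(b) is needed; Theorem 2 shows that it cannot be lowered below 1.

# Appendix

Appendices A–C prove Theorem 1. Appendix D constructs the states of Theorem 2 and treats the halting case. Appendix E treats the non-halting case. Throughout, $\tau$ is the normalised matrix trace and $\zeta=e^{2\pi i/3}$.

## A. Upper bounding the guaranteed work

We have $U_w(H+H_B)=(H'+H_B+w)U_w$, so each $\Lambda_w$ is covariant. Also $\sum_wU_w^\dagger U_w=\sum_wU_wU_w^\dagger=1$. Hence $\Lambda_{\ge W}$ is trace non-increasing, and

$$
e^W\Lambda_{\ge W}(e^{-H})\le\sum_we^w\Lambda_w(e^{-H})=\operatorname{tr}_B\Big[(e^{-H'}\otimes\gamma)\sum_wU_wU_w^\dagger\Big]=e^{-H'}.
$$

If a strategy satisfies Definition 1, then $\Phi=\frac{1-\varepsilon}{p}\Lambda_{\ge W}$ satisfies Definition 2 with $m=e^W$. Thus $W^{\varepsilon,\delta}\le\ln\mathsf M^{\varepsilon,\delta}$.

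The set of trace non-increasing completely positive maps is compact, so $\mathsf M^{\varepsilon,\delta}\to\mathsf M^\varepsilon$ as $\delta\downarrow0$. This proves all the upper bounds in Theorem 1.

## B. The bound is achievable up to the correction term

Say that an operator $a$ on medium and bath *yields* $W$ if $a(H+H_B)=(H'+H_B+W)a$.

**Lemma 1.** *If a contraction $C$ yields $W$, there are strategies whose $\Lambda_{\ge W}$ is arbitrarily close in diamond norm to $X\mapsto\operatorname{tr}_B[C(X\otimes\gamma)C^\dagger]$.*

*Proof.* Add to the bath a qubit with a large gap. In its energy basis, take

$$
U=\begin{pmatrix}C&\sqrt{1-CC^\dagger}\\ \sqrt{1-C^\dagger C}&-C^\dagger\end{pmatrix}.
$$

Suppose the qubit starts in its ground state. If it stays there, $C$ is applied and the work is exactly $W$. If it is excited, the work is below $W$ once the gap is large enough. The probability that it starts excited tends to zero as the gap grows. ∎

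**Lemma 2.** *Let $\Phi$ be covariant, completely positive and trace non-increasing, with $m\Phi(e^{-H})\le e^{-H'}$. For every $W$ and $\kappa>0$ there are a bath and finitely many operators $a_i$ yielding $W$ such that*

$$
\sum_ia_i^\dagger a_i\le1,\qquad \sum_ia_ia_i^\dagger\le q:=(1+\kappa)\frac{e^W}{m},
$$

*and $\sum_i\operatorname{tr}_B[a_i(X\otimes\gamma)a_i^\dagger]=b\,\Phi(X)$ for a constant $b\in[1-\kappa,1]$.*

*Proof.* By covariance, $\Phi$ has Kraus operators $K_1,\dots,K_h$ with $K_kH=(H'+\omega_k)K_k$. The condition on $\Phi(e^{-H})$ becomes

$$
\sum_ke^{-\omega_k}K_kK_k^\dagger\le 1/m .
$$

Give the bath levels $n\in\{0,\dots,N\}^h$, with energies $E_n=E_0+\sum_kn_k(\omega_k-W)$ and degeneracies $D_n=\lceil e^{E_n}\rceil$. Choose $E_0$ so large that $D_n\le(1+\kappa/2)e^{E_n}$ for all $n$. Let $P_n$ project onto level $n$, and let $1_k$ be the $k$th unit vector. The $a_i$ are the operators

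$$
D_{n+1_k}^{-1/2}\;K_k\otimes|n+1_k,j'\rangle\langle n,j| ,
$$

where $n\in\{0,\dots,N-1\}^h$, $1\le k\le h$, and $j,j'$ run over the degeneracies. Each yields $W$.

With $P=\sum_nP_n$ over this range of $n$, we have $\sum_i a_i^\dagger a_i=\Phi^\dagger(1)\otimes P\le1$. Also

$$
\sum_ia_ia_i^\dagger=\sum_{k,n}\frac{D_n}{D_{n+1_k}}K_kK_k^\dagger\otimes P_{n+1_k}\le(1+\kappa)\sum_ke^{W-\omega_k}K_kK_k^\dagger\otimes 1\le q .
$$

The induced map is $b\Phi$, where $b=\operatorname{tr}(\gamma P)\ge(1+\kappa/2)^{-1}(N/(N+1))^h$. Take $N$ large. ∎

We now combine the $a_i$ into a contraction. Truncated random sums are used in a similar way for noncommutative Khintchine inequalities [20], and randomised simulation of unital channels is studied in [21].

**Lemma 3.** *For operators $a_i$ as in Lemma 2, there is a finite uniform ensemble of contractions $C$ yielding $W$ such that*

$$
\Big\|\mathbb E\,C(\cdot)C^\dagger-\sum_ia_i(\cdot)a_i^\dagger\Big\|_\diamond\le\tfrac{15}{4}q .
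$$

*Proof.* Let $z_i$ be independent uniform cube roots of unity, and put $V=\sum_iz_ia_i$. Let $O$ be Hermitian with $\|O\|\le1$; it may also act on a reference system. Write

$$
V^\dagger OV=\bar X+\Delta_O,\qquad \bar X=\sum_ia_i^\dagger Oa_i,\qquad \Delta_O=\sum_{i\ne j}\bar z_iz_j\,a_i^\dagger Oa_j .
$$

Then $\|\bar X\|\le1$, $\mathbb E\Delta_O=0$, and

$$
\mathbb E\Delta_O^2=\sum_{i\ne j}a_i^\dagger Oa_ja_j^\dagger Oa_i\le q . \tag{2}
$$

Let $\Delta$ be $\Delta_O$ for $O=1$, so that $0\le V^\dagger V\le1+\Delta$. Define

$$
R=(1+\Delta/2)^{-1},\qquad C=VR .
$$

Then $\|R\|\le2$ and $C^\dagger C\le(1+\Delta)(1+\Delta/2)^{-2}\le1$. Since $\Delta$ commutes with $H+H_B$, the operator $C$ yields $W$.

Put $X=C^\dagger OC$, so $\|X\|\le1$. From $X(1+\Delta/2)=R(\bar X+\Delta_O)$ and $R=1-R\Delta/2$ we get

$$
X-\bar X=R\Delta_O-\tfrac12R\Delta\bar X-\tfrac12X\Delta .
$$

By (2), $(\mathbb E\|(X-\bar X)\psi\|^2)^{1/2}\le\frac72\sqrt q$ for every fixed unit vector $\psi$.

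On the other hand, $\bar X=\mathbb E[(1+\Delta/2)X(1+\Delta/2)]$. Using $\mathbb E\Delta=0$,

$$
\langle\psi|\bar X-\mathbb EX|\psi\rangle=\operatorname{Re}\mathbb E\langle\Delta\psi,(X-\bar X)\psi\rangle+\tfrac14\mathbb E\langle\Delta\psi,X\Delta\psi\rangle .
$$

By Cauchy–Schwarz and (2), the modulus is at most $\frac72q+\frac14q$. ∎

**Proof of Theorem 1(a).** Let $(m,\Phi)$ satisfy Definition 2, and take $W=\ln m-\ln(4/\eta)$. Then $q=(1+\kappa)\eta/4$.

Store the variables $z_i$ in a degenerate bath register, whose Gibbs state is uniform. The ensemble of Lemma 3 is then a single contraction controlled by that register. By Lemma 1, $\Lambda_{\ge W}$ can be brought within $\frac{15}{16}(1+\kappa)\eta+2\kappa$ of $\Phi$ in diamond norm. This is less than $\eta$ for small $\kappa$. ∎

Taking $m=1$ gives the first claim of Corollary 3.

**Proof of Theorem 1(b).** We use a theorem of Haagerup and Thorbjørnsen [22]. Let $a_i$ be finitely many fixed matrices, and let $Y_i$ be independent $n\times n$ matrices with independent centred complex Gaussian entries of variance $1/n$. Then, almost surely,

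$$
\limsup_{n\to\infty}\Big\|\sum_ia_i\otimes Y_i\Big\|\le\Big\|\sum_ia_i^\dagger a_i\Big\|^{1/2}+\Big\|\sum_ia_ia_i^\dagger\Big\|^{1/2}.
$$

Let $(m,\Phi)$ satisfy Definition 2 with $\delta=0$, and take $W=\ln m-2\ln(2/\eta)$. In Lemma 2 this gives $q=(1+\kappa)\eta^2/4$.

Since $(1-\eta)(1+\eta/2)^2<1$, the operator $C=\sqrt{1-\eta}\sum_ia_i\otimes Y_i$ is a contraction for small $\kappa$ and large $n$. Let the $Y_i$ act on a degenerate bath register. Almost surely $\tau(Y_j^\dagger Y_i)\to\delta_{ij}$, so Lemma 1 gives $\Lambda_{\ge W}$ arbitrarily close to $(1-\eta)\Phi$. Finally, $(1-\eta)(1-\varepsilon)\ge1-\varepsilon-\eta$. ∎

## C. Recovering the relative mixedness

Let $[\sigma,H']=0$. Choose energy eigenbases $\{e_i\}$ and $\{f_j\}$ that diagonalise the dephased $\rho$ and $\sigma$, with eigenvalues $\lambda_i$ and $\nu_j$.

A covariant map commutes with dephasing. So if $(m,\Phi)$ satisfies Definition 2 with $\delta=0$, the substochastic matrix $S_{ji}=\langle f_j|\Phi(|e_i\rangle\langle e_i|)|f_j\rangle$ obeys

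$$
S\lambda=(1-\varepsilon)\nu,\qquad m\sum_iS_{ji}e^{-E_i}\le e^{-E'_j}.
$$

Conversely, any such $S$ gives an admissible $\Phi$ with Kraus operators $\sqrt{S_{ji}}\,|f_j\rangle\langle e_i|$. By the characterisation of relative submajorisation in [4], such an $S$ exists exactly when $\mathcal F_\rho(x/m)\ge(1-\varepsilon)\mathcal F_\sigma(x)$ for all $x$. Hence $\ln\mathsf M^\varepsilon$ equals (1).

For achievability, apply Lemma 2 to these Kraus operators, with any $W<\ln m$ and $\kappa$ so small that $q\le1$. The $a_i$ are multiples of distinct matrix units. Their squared coefficients form a doubly substochastic matrix, which is a convex combination of partial permutation matrices.

Multiplying the entries of these partial permutations by independent random signs gives contractions $C$ that yield $W$ and satisfy $\mathbb E\,C(\cdot)C^\dagger=\sum_ia_i(\cdot)a_i^\dagger$. A degenerate bath register approximates this mixture arbitrarily well, and Lemma 1 completes the proof of (c).

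## D. Encoding a colouring problem in a pair of states

### D.1 The undecidable problem

Let $\mathcal G$ be a finite graph without loops, possibly with repeated edges. Let $(x,y)$ be a uniformly random edge with a uniformly random orientation. Define

$$
\operatorname{def}(\mathcal G)=\inf\;\mathbb E_{xy}\,\tfrac13\big(1+2\operatorname{Re}\tau(R_x^\dagger R_y)\big).
$$

The infimum is over all finite dimensions and all assignments of unitaries with $R_x^3=1$ to the vertices. If $R_x=\sum_a\zeta^aP^x_a$, the averaged quantity equals $\sum_a\tau(P^x_aP^y_a)$. Thus $1-\operatorname{def}(\mathcal G)$ is the synchronous quantum value of the 3-colouring game.

**Theorem (Culf and Mastel [18]).** *There are a constant $\alpha>0$ and a computable map from Turing machines to graphs such that $\operatorname{def}(\mathcal G)=0$ if the machine halts, and $\operatorname{def}(\mathcal G)\ge\alpha$ otherwise.*

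The graphs in [18] are described succinctly, with a sampler for the edges. We list one edge for each seed of the sampler.

### D.2 The states

Let $\Gamma$ be the group with one generator $x$ for each vertex, subject only to $x^3=1$. A *step* is a uniformly random oriented edge $(x,y)$ together with a uniform exponent $j\in\{0,1,2\}$. Its value is $x^j$. Let $\mu_\ell$ be the distribution of the product of $\ell$ independent steps.

Fix an integer $L\ge1$. A *test* $t$ consists of:

- a number $\ell\in\{0,\dots,L-1\}$;
- an oriented edge $(x,y)$;
- exponents $j\in\{1,2\}$ and $k\in\{0,1,2\}$;
- two lists of $L$ steps.

Let $u$ and $v$ be the products of the first $\ell$ steps of the two lists. Let $N$ be the number of tests, and let $\mathbb E$ denote the uniform average over them. Given $\ell$, the elements $u,v$ are independent with distribution $\mu_\ell$, and independent of $x,y,j,k$.

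For each test, the medium has one doubly degenerate level, with basis $d^t_0,d^t_1$, and six nondegenerate levels, called *ports*. Each port $p$ has a label $g(p)\in\Gamma$:

| port | $p^t_{00}$ | $p^t_{01}$ | $p^t_{10}$ | $p^t_{11}$ | $p^t_+$ | $p^t_-$ |
|---|---|---|---|---|---|---|
| label | $u$ | $x^kv$ | $x^ju$ | $x^{j+k}v$ | $xu$ | $yu$ |

Give the $7N$ levels the energies $2^n\ln2$, for $n=1,\dots,7N$. A nonzero energy difference then determines the ordered pair of levels.

Write $[\psi]=|\psi\rangle\langle\psi|$. Let $\psi_g$ be the sum of the basis vectors of all ports labelled $g$, and let $n_g$ be their number. With $r,s\in\{0,1\}$, define

$$
16N\rho=\sum_g[\psi_g]+\sum_{t,r,s}[p^t_{rs}+d^t_s]+\sum_t[p^t_++p^t_-],
$$

$$
\begin{aligned}
16N\sigma=\sum_g[\psi_g]&+\sum_{t,r,s}\Big(\big[p^t_{rs}+\tfrac{(-1)^{rs}}{\sqrt2}d^t_r\big]+\tfrac12[d^t_{1-r}]\Big)\\
&+\sum_t\Big(\tfrac14[p^t_++p^t_-]+\tfrac34[p^t_+-p^t_-]\Big).
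\end{aligned}
$$

In each expression the three sums have traces $6N$, $8N$ and $2N$. So $\rho$ and $\sigma$ are states, and they can be computed from $\mathcal G$ and $L$.

### D.3 A colouring gives a free transition

**Lemma 4.** *If $\operatorname{def}(\mathcal G)=0$, thermal operations take $\rho$ arbitrarily close to $\sigma$.*

*Proof.* Take unitaries $R_x$ whose defect is $\beta$, and replace each by $\bigoplus_{a=0}^2\zeta^a(R_x\oplus R_x^\dagger)$. The defect is unchanged. Now $\tau(R_x)=\tau(R_x^2)=0$, and $\tau(R_x^\dagger R_y)$ is real. These unitaries define a representation $R$ of $\Gamma$. Use its space as a bath with $H_B=0$, and set

$$
U=\sum_p[p]\otimes R(g(p))+\sum_{t,r,s}\frac{(-1)^{rs}}{\sqrt2}\,|d^t_r\rangle\langle d^t_s|\otimes R(g(p^t_{rs})).
$$

On a degenerate level, $U$ is the product of $\operatorname{diag}(1,R(x^j))$, a Hadamard matrix, and $\operatorname{diag}(R(u),R(x^kv))$. Hence $U$ is unitary. It also conserves energy.

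The resulting channel fixes each $[\psi_g]$. The operators $R(g(p^t_{0s}))$ and $R(g(p^t_{1s}))$ have overlap $\tau(R_x^j)=0$. Therefore the channel maps the second sum in $\rho$ to the second sum in $\sigma$, term by term.

In the third sum, it multiplies the off-diagonal entries by $\tau(R_x^\dagger R_y)\ge-\frac12$, whereas $\sigma$ requires the factor $-\frac12$. The output is thus at distance $3\beta/16$ from $\sigma$ in trace norm, and $\beta$ can be made arbitrarily small. ∎

## E. A cheap transition gives a colouring

All constants in $O(\cdot)$ are absolute. In particular, they do not depend on the graph, on $L$ or on the bath.

We use finite direct sums of finite-dimensional spaces, with a positive weight on each summand. All operators are block diagonal. The symbol $\operatorname{Tr}$ denotes the weighted sum of the traces of the blocks, and $\|\cdot\|_1,\|\cdot\|_2$ are the associated norms. Hölder's inequality holds in this setting. So does the Powers–Størmer inequality [26], which states that $\|X^{1/2}-Y^{1/2}\|_2^2\le\|X-Y\|_1$ for $X,Y\ge0$.

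### E.1 What the coherences say about the bath

**Lemma 5.** *Suppose a strategy has $\|\Lambda_{\ge W}(\rho)-\sigma\|_1\le\eta\le1$. Then there are weighted direct sums $\mathcal K,\mathcal K'$, with the same weights, such that*

$$
\operatorname{Tr}1_{\mathcal K}=1,\qquad\operatorname{Tr}1_{\mathcal K'}=e^{-W},
$$

*and contractions $V_g:\mathcal K\to\mathcal K'$, one for each label, such that*

$$
\mathbb E\|V_u\|_2^2\ge1-O(\sqrt\eta), \tag{3}
$$

$$
\mathbb E\big\|V_u^\dagger V_{x^kv}-V_{x^ju}^\dagger V_{x^{j+k}v}\big\|_2^2=O(\eta), \tag{4}
$$

$$
\mathbb E\|V_{xu}+V_{yu}\|_2^2\le1+O(\sqrt\eta). \tag{5}
$$

*Proof.* **Coherences as overlaps.** The probability of delivering less than $W$ is at most $\eta$. Hence the unconditional output $\Lambda_{\ge-\infty}(\rho)$ is within $2\eta$ of $\sigma$.

Let $\pi_E$ and $\pi_{\le E}$ be spectral projectors of $H_B$. For $w\in\{W,-\infty\}$, define a positive semidefinite form on bath operators by

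$$
\langle X,Y\rangle_w=\frac1Z\sum_Ee^{-E}\operatorname{tr}\big[\pi_EX^\dagger\pi_{\le E-w}Y\big].
$$

Denote its seminorm by $|X|_w$. Contractions have $|X|_w\le1$. A similar representation of coherences by overlaps is used in [8].

Write $U_{aa'}=\langle a|U|a'\rangle$. If the basis vectors $a,b$ lie in different levels, then

$$
\langle a|\Lambda_{\ge w}(\rho)|b\rangle=\sum_{a',b'}\rho_{a'b'}\,\langle U_{bb'},U_{aa'}\rangle_w , \tag{6}
$$

where $a'$ runs over the level of $a$ and $b'$ over the level of $b$. Indeed, by covariance only entries with $E_{a'}-E_{b'}=E_a-E_b$ contribute, and all gaps are distinct. For those entries the work equals the energy lost by the bath.

Define

$$
X_p=U_{pp},\qquad Y^t_{rs}=\sqrt2\,(-1)^{rs}\,U_{d^t_rd^t_s},\qquad V_g=\frac1{n_g}\sum_{g(p)=g}X_p .
$$

The operators $X_p$ and $V_g$ are contractions. So is the $2\times2$ block matrix $Y^t$ with entries $(-1)^{rs}Y^t_{rs}/\sqrt2$. In particular, $\sum_{r,s}|Y^t_{rs}|_w^2\le4$. We abbreviate $X_{p^t_{rs}}$ and $X_{p^t_\pm}$ to $X^t_{rs}$ and $X^t_\pm$.

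**Three observables.** Each of the following has norm at most 1:

$$
O_1=\sum_g\frac1{n_g}\sum_{\substack{p\ne p'\\ g(p)=g(p')=g}}|p\rangle\langle p'|,
$$

$$
O_2=\sum_{t,r,s}\frac{(-1)^{rs}}{\sqrt2}|d^t_r\rangle\langle p^t_{rs}|+\text{h.c.},\qquad O_3=\sum_t|p^t_+\rangle\langle p^t_-|+\text{h.c.}
$$

Their expectation values in $\Lambda_{\ge w}(\rho)$ and in $\sigma$ therefore differ by at most $2\eta$. By (6), this gives

$$
\frac1N\sum_g\frac1{n_g}\sum_{p\ne p'}\big(1-\operatorname{Re}\langle X_p,X_{p'}\rangle_w\big)\le32\eta,
$$

$$
\mathbb E\sum_{r,s}\big(1-\operatorname{Re}\langle X^t_{rs},Y^t_{rs}\rangle_w\big)\le32\eta,\qquad \mathbb E\big(1+2\operatorname{Re}\langle X^t_+,X^t_-\rangle_w\big)\le32\eta ,
$$

where $p,p'$ run over the ports labelled $g$.

For the first inequality, use $1-\operatorname{Re}\langle X_p,X_{p'}\rangle_w\ge\frac12|X_p-X_{p'}|_w^2$ and the identity $\sum_{p,p'}|X_p-X_{p'}|_w^2=2n_g\sum_p|X_p-V_g|_w^2$. For the other two, expand the squares. We obtain

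$$
\frac1N\sum_p|X_p-V_{g(p)}|_w^2\le32\eta,\qquad \mathbb E|X^t_++X^t_-|_w^2\le1+32\eta, \tag{7}
$$

$$
\mathbb E\Big[\sum_{r,s}|X^t_{rs}-Y^t_{rs}|_w^2+\Big(4-\sum_{r,s}|X^t_{rs}|_w^2\Big)+\Big(4-\sum_{r,s}|Y^t_{rs}|_w^2\Big)\Big]\le64\eta . \tag{8}
$$

All three terms in (8) are nonnegative.

**Work as a ratio of dimensions.** For real $\theta$, let $\mathcal K_\theta$ and $\mathcal K'_\theta$ be the ranges of $\pi_{\le\theta}$ and $\pi_{\le\theta-W}$. Set

$$
\operatorname{Tr}=\frac1Z\int d\theta\,e^{-\theta}\operatorname{tr}.
$$

Only finitely many pairs of spaces occur, so this defines finite weighted direct sums $\mathcal K$ and $\mathcal K'$. Since $\int_E^\infty e^{-\theta}d\theta=e^{-E}$, their identities have traces $1$ and $e^{-W}$.

Regard each bath operator $X$ as the family $\pi_{\le\theta-W}X\pi_{\le\theta}$, which maps $\mathcal K$ to $\mathcal K'$. This is linear in $X$ and preserves contractions, including the block matrices $Y^t$. For $\theta\ge E$ we have $\pi_{\le E-W}\le\pi_{\le\theta-W}\le1$. Hence

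$$
|X|_W\le\|X\|_2\le|X|_{-\infty}.
$$

Use $w=-\infty$ for the upper bounds in (7) and (8), and $w=W$ for the lower bounds. Then all of (7) and (8) hold for $\|\cdot\|_2$, with a larger constant in (8). The triangle inequality now gives (3) and (5).

Since $0\le1-Y^{t\dagger}Y^t\le1$,

$$
\mathbb E\|1-Y^{t\dagger}Y^t\|_2^2\le\mathbb E\operatorname{Tr}(1-Y^{t\dagger}Y^t)=\tfrac12\,\mathbb E\Big(4-\sum_{r,s}\|Y^t_{rs}\|_2^2\Big)=O(\eta).
$$

An off-diagonal block of $Y^{t\dagger}Y^t$ is $\frac12(Y^{t\dagger}_{00}Y^t_{01}-Y^{t\dagger}_{10}Y^t_{11})$. By (7) and (8), each $Y^t_{rs}$ differs from $V_{g(p^t_{rs})}$ by $O(\eta)$ in mean squared 2-norm. All these operators have norm at most $\sqrt2$, so substituting gives (4). ∎

### E.2 Recovering the colouring

**Lemma 6.** *Suppose the conclusions of Lemma 5 hold with $e^{-W}\le m$, where $m\ge1$. If*

$$
\xi:=\sqrt{m\eta}+\frac{\ln(1+m)}{L}\le1,
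$$

*then $\operatorname{def}(\mathcal G)=O(\xi^{1/8})$.*

Step 1 below adapts the entropy method for random walks on groups [23]. Step 3 uses Connes' spectral cutting [24], in the manner of [25].

*Proof.* For $g=x^j$, form the row operator

$$
A^g_\ell=\big(\sqrt{\mu_\ell(u)}\,V_{gu}\big)_{u},
$$

which maps a direct sum of copies of $\mathcal K$ into $\mathcal K'$. Put $T^g_\ell=A^g_\ell A^{g\dagger}_\ell$. We omit the superscript when $g=1$, and sometimes omit $\ell$. Then $0\le T^g_\ell\le1$ and $\operatorname{Tr}T^g_\ell\le1$. Averaging over one step $g$ gives $T_{\ell+1}=\mathbb E_gT^g_\ell$.

In this notation, (3)–(5) say that

$$
\mathbb E\operatorname{Tr}T\ge1-O(\xi),\qquad \mathbb E\|A^x+A^y\|_2^2\le1+O(\xi), \tag{9}
$$

and that, for all $j,k\in\{0,1,2\}$,

$$
\mathbb E_{\ell,x}\big\|A^{x^j\dagger}A^{x^{j+k}}-A^\dagger A^{x^k}\big\|_2^2=O(\eta). \tag{10}
$$

**Step 1: $T$ is almost invariant.** Let

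$$
\phi(z)=(z+1/m)\ln(1+mz)-z,\qquad F(X)=\operatorname{Tr}\phi(X).
$$

We have $\phi(0)=0$ and $\phi'(z)=\ln(1+mz)$. Thus $F(AA^\dagger)=F(A^\dagger A)$ and $0\le F(T_\ell)\le\ln(1+m)$.

Moreover $\phi'(z)^2\le mz$, so $\|\phi'(X)\|_2\le\sqrt m$ for every $X\ge0$ with $\operatorname{Tr}X\le1$. On this convex set, $F$ is therefore $\sqrt m$-Lipschitz in the 2-norm. Applying this to $A^{g\dagger}A^g$ and $A^\dagger A$, and using (10) with $k=0$, gives

$$
\mathbb E_{\ell,g}\,|F(T^g_\ell)-F(T_\ell)|=O(\sqrt{m\eta}). \tag{11}
$$

Let $D(X\|Y)=\operatorname{Tr}[X\ln X-X\ln Y-X+Y]$. Klein's inequality and the scalar bound $a\ln(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$ give $D(X\|Y)\ge\|X^{1/2}-Y^{1/2}\|_2^2$. If both traces are at most 2, Hölder's inequality then gives $\|X-Y\|_1^2\le8D(X\|Y)$.

The operators $T^g_\ell+1/m$ on $\mathcal K'$ have trace at most 2. Also, $\phi(z)$ differs from $(z+1/m)\ln(z+1/m)$ by an affine function. Consequently

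$$
\mathbb E_gF(T^g_\ell)-F(T_{\ell+1})=\mathbb E_gD\big(T^g_\ell+\tfrac1m\,\big\|\,T_{\ell+1}+\tfrac1m\big)\ge\tfrac18\,\mathbb E_g\|T^g_\ell-T_{\ell+1}\|_1^2 .
$$

Average over $\ell$. By (11) and telescoping, the left side is at most $O(\sqrt{m\eta})+(F(T_0)-F(T_L))/L$, which is $O(\xi)$. The exponents $j=0$ and $j=1$ each have probability $1/3$, so the triangle inequality gives

$$
\mathbb E_{\ell,x}\|T^x-T\|_1^2=O(\xi). \tag{12}
$$

**Step 2: constructing unitaries of order three.** Fix $\ell$ and $x$. For $a\in\{0,1,2\}$ put

$$
B_a=\tfrac13\sum_j\zeta^{-aj}A^{x^j},\qquad\text{so that}\qquad A=\sum_aB_a,\quad A^x=\sum_a\zeta^aB_a .
$$

Then

$$
B_a^\dagger B_b=\tfrac19\sum_{j,k}\zeta^{(a-b)j-bk}A^{x^j\dagger}A^{x^{j+k}} .
$$

For $a\ne b$ this sum vanishes if each product is replaced by $A^\dagger A^{x^k}$. Hence (10) gives $\mathbb E\|B_a^\dagger B_b\|_2^2=O(\eta)$.

The operator $B_a^\dagger B_b$ factors through $\mathcal K'$, so its support projector has trace at most $m$. By Cauchy–Schwarz,

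$$
\mathbb E\|B_a^\dagger B_b\|_1=O(\sqrt{m\eta})=O(\xi)\qquad(a\ne b).
$$

Let $B=(B_0\ B_1\ B_2)$, and let $Q$ be the block diagonal part of $B^\dagger B$. The Powers–Størmer inequality gives $\mathbb E\||B|-Q^{1/2}\|_2^2=O(\xi)$.

Write $B=J|B|$ for the polar decomposition, and embed $\mathcal K'$ in $\mathcal K'\otimes\mathbb C^3$. The range of $Q$ contains that of $|B|$. In each summand its dimension is at most three times that of $\mathcal K'$. Thus $J$ extends to an isometry from the range of $Q$ into $\mathcal K'\otimes\mathbb C^3$.

The three blocks $\tilde B_a$ of $JQ^{1/2}$ have mutually orthogonal ranges, and $\mathbb E\sum_a\|B_a-\tilde B_a\|_2^2=O(\xi)$. Choose a unitary $R_x$ on $\mathcal K'\otimes\mathbb C^3$, with $R_x^3=1$, that equals $\zeta^a$ on the range of $\tilde B_a$. It depends only on $\ell$ and $x$. Since

$$
R_xA-A^x=\sum_a(R_x-\zeta^a)(B_a-\tilde B_a),
$$

we have $\mathbb E\|R_xA-A^x\|_2^2=O(\xi)$.

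Note that $\|R_xTR_x^\dagger-T^x\|_1\le2\|R_xA-A^x\|_2$, and that $x$ and $y$ have the same distribution. Together with (9) and (12), this gives

$$
\mathbb E\|R_xTR_x^\dagger-T\|_1=O(\xi^{1/2}),\qquad \mathbb E\|(R_x+R_y)A\|_2^2\le1+O(\xi^{1/2}). \tag{13}
$$

**Step 3: passing to a trace.** Write $\chi_\lambda(X)$ for the projector onto the eigenvalues of $X$ above $\lambda$. For $X,Y\ge0$,

$$
\int_0^\infty\|\chi_\lambda(X)-\chi_\lambda(Y)\|_2^2\,d\lambda\le\|X^{1/2}-Y^{1/2}\|_2\,\|X^{1/2}+Y^{1/2}\|_2 .
$$

To see this, expand in the two eigenbases. The left side is the sum of the differences $|x_i-y_j|$ of eigenvalues, weighted by the squared overlaps, and Cauchy–Schwarz applies.

Take $X=T$ and $Y=R_xTR_x^\dagger$, and write $\chi=\chi_\lambda(T)$. The Powers–Størmer inequality and (13) give

$$
\mathbb E\int_0^\infty\|[R_x,\chi]\|_2^2\,d\lambda=O(\xi^{1/4}). \tag{14}
$$

Fix $\ell$, $\lambda$ and $x$, and put $\epsilon=\|[R_x,\chi]\|_2$. Let $S$ be a unitary polar factor of $\chi R_x\chi$ on the range of $\chi$. Then

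$$
\|\chi R_x\chi-S\|_2^2\le\operatorname{Tr}\big(\chi-|\chi R_x\chi|^2\big)=\|(1-\chi)R_x\chi\|_2^2\le\epsilon^2 .
$$

Hence $\|R_x\chi-S\|_2\le2\epsilon$. Since $R_x^3=1$, telescoping gives $\|\chi-S^3\|_2\le6\epsilon$.

A point $z$ on the unit circle is within $|z^3-1|$ of the nearest cube root of unity. Rounding the eigenvalues of $S$ therefore produces a unitary $\tilde R_x$ on the range of $\chi$ with

$$
\tilde R_x^3=\chi,\qquad\|\tilde R_x-R_x\chi\|_2\le8\epsilon .
$$

In each summand, the $\tilde R_x$ are an admissible assignment in the definition of $\operatorname{def}(\mathcal G)$. Thus

$$
\mathbb E_{xy}\|\tilde R_x+\tilde R_y\|_2^2\ge\big(1+3\operatorname{def}(\mathcal G)\big)\operatorname{Tr}\chi .
$$

Integrate over $\lambda$ and average over $\ell$. Because $\int_0^\infty\chi\,d\lambda=T$, we have $\int_0^\infty\|(R_x+R_y)\chi\|_2^2\,d\lambda=\|(R_x+R_y)A\|_2^2$. The triangle inequality with (13) and (14) now yields

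$$
\sqrt{\big(1+3\operatorname{def}(\mathcal G)\big)\,\mathbb E\operatorname{Tr}T}\le1+O(\xi^{1/8}).
$$

By (9), $\operatorname{def}(\mathcal G)=O(\xi^{1/8})$. ∎

### E.3 Proof of Theorem 2

Choose a rational $c\in(0,\frac14]$ so small that the bound in Lemma 6 is below $\alpha$ whenever $\xi\le\sqrt c+c$. Given the machine and $\eta\le c$, compute the graph of D.1. Then compute the states of D.2 with $L=\lceil1/\eta\rceil$.

If the machine halts, Lemma 4 gives the first assertion.

Suppose it does not halt, and put $m=c/\eta\ge1$. If a strategy had $\|\Lambda_{\ge W}(\rho)-\sigma\|_1\le\eta$ with $W\ge-\ln m$, Lemmas 5 and 6 would apply with

$$
\xi=\sqrt{m\eta}+\frac{\ln(1+m)}{L}\le\sqrt c+c .
$$

This would give $\operatorname{def}(\mathcal G)<\alpha$, a contradiction.

Finally, if $p\in[1-\varepsilon,1]$ and $\|\Lambda_{\ge W}(\rho)-p\sigma\|_1\le\delta$, then $\|\Lambda_{\ge W}(\rho)-\sigma\|_1\le\varepsilon+\delta$. The bound on $W^{\varepsilon,\delta}$ follows. ∎
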